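\documentclass[11pt,reqno]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=(\roman*),itemsep=1pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\ep}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\floor}[1]{\lfloor#1\rfloor}
\newcommand{\ceil}[1]{\lceil#1\rceil}

\title{Seymour's conjecture on powers of Hamiltonian cycles\\ holds for $n\geq Ck$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1974, Seymour conjectured that every graph on $n$ vertices with minimum degree at least $kn/(k+1)$ contains the $k$th power of a Hamiltonian cycle. Koml\'os, S\'ark\"ozy and Szemer\'edi proved this for fixed $k$ and $n\geq n_0(k)$, where $n_0(k)$ comes from the regularity lemma. We prove the conjecture whenever $n\geq Ck$, where $C$ is an absolute constant. Equivalently, if $\Delta$ is a large enough constant or is larger still, then the vertices of every $n$-vertex graph of maximum degree $\Delta$ can be placed around a cycle so that adjacent vertices are at distance at least $\floor{n/(\Delta+1)}$.
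\end{abstract}

\section{Introduction}

\subsection{Notation and Definitions}

All graphs are finite and simple. We write $N(v)$ for the neighborhood of $v$ and $\deg(v,A)=|N(v)\cap A|$, and we write $\delta(G)$ and $\Delta(G)$ for the minimum and maximum degree. For a function $w$ on vertices, $w(A)=\sum_{v\in A}w(v)$. By $a\ll b$ we mean that $a$ is positive and sufficiently small in terms of $b$.

In a cyclic ordering, the \emph{distance} between two positions is the number of steps along the shorter arc joining them. The \emph{length} of an edge is the distance between its ends. A set of positions is \emph{$r$-separated} if any two of them are at distance at least $r$. The $k$th power $C_n^k$ of the cycle $C_n$ has an edge between any two vertices at distance at most $k$. So a graph $G$ on $n$ vertices contains $C_n^k$ if and only if its complement has a cyclic ordering in which every edge has length at least $k+1$.

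\subsection{Powers of Cycles}

Dirac \cite{Di} showed that minimum degree $n/2$ forces a Hamiltonian cycle. Hajnal and Szemer\'edi \cite{HS} showed that minimum degree $kn/(k+1)$ forces $\floor{n/(k+1)}$ disjoint copies of $K_{k+1}$. The following conjecture \cite{Se} contains both theorems. Its case $k=2$ is due to P\'osa.

\begin{conjecture}[Seymour]\label{sey}
Every graph $G$ on $n\ge3$ vertices with $\delta(G)\geq \frac{kn}{k+1}$ contains $C_n^k$.
\end{conjecture}

The degree condition is sharp, because $C_n^k$ has no independent set larger than $n/(k+1)$ when $n>k$. For $k=2$, Fan and Kierstead \cite{FK} found the square of a Hamiltonian path for every $n$. The main result for general $k$ was proved with the regularity and blow-up lemmas.

\begin{theorem}[Koml\'os-S\'ark\"ozy-Szemer\'edi \cite{KSS}]\label{KSS}
For every $k$ there exists $n_0(k)$ such that Conjecture \ref{sey} holds for $n\geq n_0(k)$.
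\end{theorem}

Much of the later work has aimed at reducing $n_0$. Levitt, S\'ark\"ozy and Szemer\'edi \cite{LSS} removed the regularity lemma from the case $k=2$, and Ch\^au, DeBiasio and Kierstead \cite{CDK} showed that $n_0(2)\leq 2\times10^8$. DeBiasio, Faizullah and Khan \cite{DFK} removed it from Ch\^au's Ore-type theorem \cite{Ch}, and Jamshed and Szemer\'edi \cite{JS} removed it from Theorem \ref{KSS}. There are also many extensions of Theorem \ref{KSS} to other degree conditions and other spanning graphs; see \cite{LS,WW}. All of these results treat $k$ as fixed. To our knowledge, no bound on $n_0(k)$ polynomial in $k$ was known.

\subsection{Powers that grow with the number of vertices}

We show that $n_0(k)$ can be taken linear in $k$.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that the following holds for all $k\geq1$ and $n\geq Ck$. If $G$ is a graph on $n$ vertices with $\delta(G)\geq\frac{kn}{k+1}$, then $C_n^k\subseteq G$.
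\end{theorem}

For comparison, when $n<2k+2$ the degree condition says that $G$ is complete. We prove the theorem in its complementary form.

\begin{theorem}\label{comp}
There exists $q_0$ such that for all integers $q\geq q_0$ and $r\geq1$, every graph $H$ on $rq$ vertices with $\Delta(H)<q$ has a cyclic ordering in which every edge has length at least $r$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main} from Theorem \ref{comp}]
Let $C=2q_0$, $q=\floor{n/(k+1)}$ and $r=\floor{n/q}+1\geq k+2$. Then $q\ge q_0$, and the complement of $G$ has maximum degree less than $q$. Add to the complement a disjoint clique on $rq-n\leq q$ vertices, apply Theorem \ref{comp}, and delete the clique. Any $r-1$ consecutive positions contained at most one vertex of the clique, so every edge still has length at least $r-1\ge k+1$.
\end{proof}

Thus Conjecture \ref{sey} can fail only when the complement of $G$ has maximum degree below an absolute constant. We do not settle these remaining cases, which include P\'osa's conjecture for small $n$. Our constant $C$ is very large, since we use Theorem \ref{KSS} and the regularity lemma with parameters bounded by absolute constants.

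The ratio $n/k$ is the natural quantity to assume large. Indeed, the deletion argument above shows that if $H$ fails the conclusion of Theorem \ref{comp} for $(q,r)$, then $H$ together with a disjoint $K_q$ fails it for $(q,r+1)$. So Conjecture \ref{sey} for all $n$ above an absolute constant is equivalent to the whole conjecture.

\subsection{Outline of the Proof}

Fix a sufficiently small absolute constant $\eta$ such that $1/\eta$ is an integer, and put
\[
\xi=\eta^{49},\qquad \gamma=\eta^{100},\qquad \ep=\eta^{1000}.
\]
From now on $q$ is sufficiently large. A clique on $q$ vertices must be spaced exactly evenly around the cycle, and our extremal condition describes sets that resemble such a clique.

\begin{definition}[Extremal]
An \emph{$\alpha$-core} is a non-empty set $Q$ of at most $q$ vertices such that $\deg(v,Q)\geq(1-\alpha)q$ for all $v\in Q$.
\end{definition}

\begin{fact}\label{sparse}
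In a graph with no $\alpha$-core, where $0<\alpha<1$, every set of at most $q$ vertices spans at most $(1-\alpha^2/4)q^2/2$ edges.
\end{fact}

\begin{proof}
Suppose some set spans more edges, and pad the graph it induces to $q$ vertices with isolated vertices. Then $\sum_v(q-\deg(v))<\alpha^2q^2/4$, so fewer than $\alpha q/2$ vertices have degree at most $(1-\alpha/2)q$. The other vertices form an $\alpha$-core.
\end{proof}

The graph $H$ may have any number of cores. In Section \ref{sec:ext} we remove them and show that they can be put back into any ordering of the rest that obeys some extra constraints. The next definition records these constraints.

\begin{definition}[System]
A \emph{system} consists of a graph $J$, a spanning subgraph $F\subseteq J$, a set $X\subseteq V(J)$, and a possibly empty family of \emph{weights} $w_i:V(J)\to\mathbb Z_{\geq0}$ such that:
\begin{enumerate}[label=(S\arabic*)]
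\item $\deg_J(v)+\sum_iw_i(v)$ is at most $q-1$ for all $v$, and at most $(1-2\eta)q$ for $v\in X$;
\item every edge of $F$ meets $X$, and $\Delta(F)\leq\xi q$;
\item $w_i(v)\leq6\eta q$ and $w_i(V(J))\leq\xi q^2$ for all $i$ and $v$.
\end{enumerate}
An \emph{$R$-layout} is a cyclic ordering of $V(J)$ in which edges of $J$ have length at least $R$, edges of $F$ have length at least $3R$, and $w_i(W)\leq q/50$ for every $i$ and every set $W$ of $4R$ consecutive vertices.

Let $R=\ceil{|V(J)|/q}$. The \emph{completion} of the system is obtained by adding to $J$ a disjoint clique of $Rq-|V(J)|$ \emph{dummy} vertices of weight zero. The system is \emph{solvable} if it is empty or its completion has an $R$-layout.
\end{definition}

In Section \ref{sec:large} we solve systems without cores when $R$ is large. We cover most vertices by random independent sets of size slightly more than $R$. The paths running forward through consecutive sets behave like a subcritical branching process, and this lets us order all of the sets consistently. In Section \ref{sec:bounded} we solve systems with bounded $R$, using the vertices of $X$ to make connections. Section \ref{sec:final} shows that one of these results, or Theorem \ref{KSS}, applies once we choose correctly which cores to remove.

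The split into near-cliques and a sparse remainder follows Molloy and Reed \cite{MR}. Both non-extremal arguments follow the plan of covering, connecting and inserting used in \cite{KSS,DFK}.

\section{Extremal case}\label{sec:ext}

We use the local lemma in the following form. Setting (a) and the last sentence are from Moser and Tardos \cite{MT}. Setting (b) goes back to Erd\H{o}s and Spencer \cite{ES}; see \cite{HaS} for this version.

\begin{lemma}[Local lemma]\label{LLL}
Consider finitely many events in one of two settings.
\begin{enumerate}[label=(\alph*)]
\item Each event is determined by a subset of a family of independent variables, and $E\sim E'$ if the two subsets meet.
\item We choose independent uniformly random bijections, each event prescribes the images of some elements, and $E\sim E'$ if they involve a common element of the domain or range of a bijection.
\end{enumerate}
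Suppose there are $x_E\in[0,1)$ with $\PP(E)\leq x_E\prod_{E'\sim E,\,E'\neq E}(1-x_{E'})$ for all $E$. Then with positive probability no event occurs. In (a), if we take a random sample and keep resampling the variables of an event that occurs, then $E$ is resampled at most $x_E/(1-x_E)$ times in expectation.
\end{lemma}

In this section $H$ is a counterexample to Theorem \ref{comp} for our value of $q$, with $r$ as small as possible. Let $\{Q_i:i\in I_0\}$ be a maximal family of disjoint $\ep$-cores of $H$, and let
\[
K_i=\{v:\deg(v,Q_i)\geq(1-\gamma)q\}\supseteq Q_i .
\]
The sets $K_i$ are disjoint, and each vertex of $K_i$ has at most $\gamma q$ neighbors outside $K_i$. Let $\bar e_i$ be the number of non-edges inside $K_i$, and put
\[
\ep_i=\big||K_i|-q\big|/q+\bar e_i/q^2 .
\]

\begin{lemma}\label{cliques}
If $\alpha\leq\ep$, then every $\alpha$-core of $H$ lies in some $K_i$ with $\ep_i\leq3\alpha$. For every $i$ we have $\ep_i\leq3\ep$, each vertex of $K_i$ has at most $2\gamma q$ non-neighbors in $K_i$, and at most $2\ep_iq^2$ edges leave $K_i$.
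\end{lemma}

\begin{proof}
An $\alpha$-core $Q$ shares a vertex with some $Q_i$. That vertex has at most $\alpha q$ neighbors outside $Q$, so $|Q\cap Q_i|\geq(1-2\ep)q$. Hence $Q\subseteq K_i$, and every vertex of $K_i$ has at least $q/2$ neighbors in $Q$. At most $\alpha q^2$ edges leave $Q$, so $|K_i\setminus Q|\leq2\alpha q$. Therefore $||K_i|-q|\leq2\alpha q$, each vertex of $K_i$ has at most $2\gamma q$ non-neighbors in $K_i$, and $\bar e_i\leq\alpha q^2/2+4\alpha\gamma q^2\leq\alpha q^2$. This applies in particular to $Q=Q_i$ with $\alpha=\ep$. Finally, at most $|K_i|(q-|K_i|)+2\bar e_i\leq2\ep_iq^2$ edges leave $K_i$.
\end{proof}

A non-edge inside $K_i$ is \emph{isolated} if it meets no other non-edge inside $K_i$.

\begin{lemma}\label{surgery}
If $|K_i|=q+1$, then $K_i$ contains fewer than $q/8$ isolated non-edges.
\end{lemma}

\begin{proof}
Suppose not. Replace $K_i$ by a single isolated vertex $z$. By minimality, the new graph has a cyclic ordering with all edges of length at least $r-1$. Starting after $z$, cut the other vertices into $q$ intervals, the second of size $r-2$ and the rest of size $r-1$. Replace $z$ by two empty positions, and put one empty position at each of the other $q-1$ cuts. Every arc joining the ends of an edge gets longer, so all edges now have length at least $r$.

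Only two pairs of empty positions are at distance less than $r$, and these pairs are disjoint. Fill them with two isolated non-edges. The ends of an isolated non-edge have $q-1$ neighbors in $K_i$, and so none outside. Thus at most $3q/4+1$ vertices of $K_i$ have outside neighbors, and each is barred from at most $2\gamma q$ of the remaining $q-3$ positions. Place these vertices greedily and then place the rest. This shows that $H$ is not a counterexample.
\end{proof}

We intend to place $K_i$ on an $r$-separated set. There are two obstacles: $K_i$ may be too large, and a few outside vertices may between them be adjacent to all of $K_i$. Accordingly, let
\[
t_i=\max\{|K_i|-q,\floor{\bar e_i/q}\}\le \ep_iq,\qquad Y_i=\{v\notin K_i:\deg(v,K_i)\geq5\eta q\}.
\]
The set $Y_i$ meets no $K_j$. We will choose $Z_i\subseteq K_i$ of size $t_i$ and put $X_i=Y_i\cup Z_i$ and $K_i^*=K_i\setminus Z_i$. For any such choice,
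\begin{equation}\label{Xi}
(1-6\ep)q\leq|K_i^*|\leq q,\qquad |X_i|\leq\ep_iq/\eta,\qquad\text{and each vertex lies in at most $1/\eta$ sets $X_i$.}
\end{equation}

\begin{lemma}\label{companions}
We can choose the sets $Z_i$, and for each $i$ and $x\in X_i$ two non-neighbors of $x$ in $K_i^*$, called \emph{companions} of $x$, so that:
\begin{enumerate}
\item all companions are distinct, and companions of the same vertex that lie in different sets $K_i$ are non-adjacent;
\item each companion in $K_i$ has at most $2\ep_i^{1/3}q$ neighbors outside $K_i$;
\item each vertex of $H$ is adjacent to at most $2\eta^{50}q$ companions.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M=\eta^{-50}$. We may ignore those $i$ with $\ep_i=0$. Call a vertex of $K_i$ \emph{typical} if it has fewer than $\ep_i^{1/3}q$ non-neighbors in $K_i$. Typical vertices satisfy the bound in (ii), and all but $2\ep_i^{2/3}q$ vertices of $K_i$ are typical. A \emph{cherry} is a vertex of $K_i$, called its center, together with two typical non-neighbors in $K_i$.

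We claim that $K_i$ contains $Mt_i$ disjoint cherries. If not, then $t_i\geq1$ and a maximal family of disjoint cherries covers a set $B$ with $|B|\leq3Mt_i$. A non-typical vertex has at least $(\ep_i^{1/3}-2\ep_i^{2/3}-3M\ep_i)q\geq2\ep_iq\geq2$ typical non-neighbors outside $B$, so it lies in $B$. Hence the non-edges inside $K_i\setminus B$ form a matching. At most $2\gamma q|B|\leq t_iq/100$ non-edges meet $B$, so
\[
\bar e_i\leq t_iq/100+|K_i|/2 .
\]
This rules out $t_i=\floor{\bar e_i/q}$. So $|K_i|=q+t_i$, and every vertex of $K_i$ has at least $t_i$ non-neighbors in $K_i$. The same inequality now forces $t_i=1$. There are then at least $q/2$ non-edges. At most $q/100$ of them meet $B$, and each of these touches at most one non-edge of the matching. All the others are isolated, contrary to Lemma \ref{surgery}.

Divide the cherries into $t_i$ lists of size $M$. Next, for each $i$ and $x\in Y_i$, choose a list of $M$ pairs of typical non-neighbors of $x$ in $K_i$. Do this greedily, using new vertices each time and avoiding the neighbors of vertices already listed for $x$ in other sets $K_j$. This is possible because $x$ has at least $(\gamma-\ep)q$ non-neighbors in $Q_i$, while the number of excluded vertices is at most
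\[
2\ep_i^{2/3}q+3M\ep_iq/\eta+(2M/\eta)\cdot2(3\ep)^{1/3}q<\gamma q/2 .
\]

Select one member of each list uniformly and independently. The selected centers form the sets $Z_i$, and the other selected vertices are the companions. Then (i) and (ii) hold. The number of companions adjacent to a given vertex is a sum of independent variables in $[0,2]$ with mean at most $q/M$. By Chernoff's inequality it exceeds $2q/M$ with probability at most $e^{-q/(6M)}$. Each such event shares variables with at most $2Mq^2$ others, so Lemma \ref{LLL} gives (iii).
\end{proof}

For $I\subseteq I_0$ we now define the system $\cS_I$ that results from removing the sets $K_i^*$ with $i\in I$. Only companions in these sets are considered. Let
\[
S=V(H)\setminus\bigcup_{i\in I}K_i^*,\qquad X=\bigcup_{i\in I}X_i\subseteq S .
\]
For $v\in S$, let $\hat v$ consist of $v$ and its companions. The graph $F$ joins each $x\in X_i$, for $i\in I$, to
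\begin{itemize}[itemsep=0pt]
\item every other vertex of $X_i$, and
\item every other $v\in S$ such that a companion of $x$ in $K_i$ has a neighbor in $\hat v\setminus K_i$.
\end{itemize}
Let $J=H[S]\cup F$. For $i\in I$, let $w_i(v)$ be the number of edges of $H$ between $\hat v\setminus(K_i\cup X_i)$ and the vertices of $K_i^*$ that are not companions.

\begin{lemma}\label{system}
$\cS_I$ is a system, and $w_i(S)\leq2\ep_iq^2$. If $J$ has an $\alpha$-core with $\alpha\leq\ep$, then $\ep_i\leq3\alpha$ for some $i\in I_0\setminus I$.
\end{lemma}

\begin{proof}
By \eqref{Xi} and Lemma \ref{companions}(iii), $\Delta(F)\leq(3\ep/\eta^2+2\gamma/\eta+2\eta^{50})q\leq\xi q$. Also $w_i(v)\leq(5\eta+2\gamma/\eta)q$, and $w_i(S)$ counts distinct edges leaving $K_i$. This gives (S2), (S3) and the bound on $w_i(S)$.

For $v\notin X$, each edge of $F$ at $v$ comes from a different edge of $H$ between $v$ and a companion, and the weights do not count such edges. So (S1) holds for $v$. A vertex $v\in X_i$ sends at least $4\eta q$ edges to $K_i^*$. These appear neither in $H[S]$ nor in the weights, so the sum in (S1) is at most $(1-4\eta+\xi+2\gamma/\eta)q\le(1-2\eta)q$.

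By (S1) an $\alpha$-core of $J$ avoids $X$, so it is an $\alpha$-core of $H$. The last statement now follows from Lemma \ref{cliques}, since $|K_i\cap S|\leq3\ep q$ for $i\in I$.
\end{proof}

The next lemma is the main result of this section.

\begin{lemma}[Extension Lemma]\label{extension}
Each of the following conditions implies that $H$ has a cyclic ordering with all edges of length at least $r$.
\begin{enumerate}[label=(\alph*)]
\item $\cS_I$ is solvable.
\item For some $R\geq1$ we have $\sum_{i\in I}(q-|K_i^*|)\geq3Rq$, and adding isolated dummy vertices of weight zero to $\cS_I$ gives a system on $Rq$ vertices that has an $R$-layout.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases we have an $R$-layout on $Rq$ vertices with $R\leq r$; if $S$ is empty in (a), take $R=0$. Move the vertex in position $aR+b$, where $0\leq b<R$, to position $ar+b$ of $\mathbb Z_{rq}$. For every integer $j$, distances of at least $jR$ become distances of at least $jr$. Any $4r$ consecutive positions receive $4R$ consecutive vertices of the layout. Now delete the dummy vertices.

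\emph{Dividing the empty positions.} We claim that the empty positions can be partitioned into $r$-separated sets $P_i$, $i\in I$, with $|P_i|=|K_i^*|$. We use an exchange argument of de Werra \cite{dW}. Given disjoint $r$-separated sets $P,P'$ with $|P|>|P'|$, join two of their positions if they are at distance less than $r$. This graph is bipartite with maximum degree at most $2$, so some component has exactly one more element in $P$ than in $P'$. Swapping that component gives $r$-separated sets of sizes $|P|-1$ and $|P'|+1$. Such unit transfers turn an integer sequence, padded with zeros, into any sequence that it majorizes. So it suffices to find a partition into $r$-separated sets whose sizes majorize the sizes $a_1\geq a_2\geq\cdots$ of the sets $K_i^*$.

In (a), take the $r-R$ unused residue classes modulo $r$ and the set of dummy positions. This works because every $a_j\leq q$. In (b), partition the empty positions by their residue modulo $r$. This gives $r$ sets, at least $r-R$ of which have size $q$. We have $|I|q\geq\sum_ja_j+3Rq\geq(r+2R)q$ and every $a_j\geq q/2$. Hence $a_1+\dots+a_r\leq(r-R)q$, and majorization follows.

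\emph{Placing companions.} For $x\in X_i$, at most two positions of $P_i$ are at distance less than $r$ from $x$. Fill them with companions of $x$ from $K_i$. No position is claimed twice, because $X_i$ is a clique of $F$.

Let $y\in K_i$ be a placed companion of $x$, and let $y'$ be a placed neighbor of $y$. If $y'\in K_i^*$, then both occupy positions of $P_i$. Otherwise $y'\in\hat v$ for some $v\in S$. Here $v\neq x$ by Lemma \ref{companions}, and $xv\in E(F)$ by the definition of $F$, so $x$ and $v$ are at distance at least $3r$. In either case $yy'$ has length at least $r$.

\emph{Placing the rest.} Independently for each $i$, map the unplaced vertices of $K_i^*$ to the empty positions of $P_i$ by a uniformly random bijection. There are at least $0.9q$ of each. A bad event of the first kind sends a given vertex to a given position at distance less than $r$ from a neighbor that is already placed. A bad event of the second kind sends two given adjacent vertices from different sets $K_i^*$ to given positions at distance less than $r$.

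The empty positions of $P_i$ are at distance at least $r$ from all placed vertices of $K_i\cup X_i$. So a vertex is involved in at most $2\gamma q$ events of the first kind. Now fix an empty position $p\in P_i$. Every placed vertex at distance less than $r$ from $p$ lies in $\hat v\setminus(K_i\cup X_i)$ for some $v$ at distance less than $2r$ from $p$. These vertices $v$ have total weight $w_i$ at most $q/50$. Hence $p$ is involved in at most $q/50+2|X_i|\leq q/40$ events of the first kind. Each vertex and each position is involved in at most $2\gamma q^2$ events of the second kind.

So the probabilities of the events involving any one vertex or position sum to at most $1/16$. Each event involves at most four vertices and positions in total, and Lemma \ref{LLL}(b) applies with $x_E=2\PP(E)$.
\end{proof}

\section{Non-extremal case: large powers}\label{sec:large}

\begin{theorem}\label{large}
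There is an integer $r_0$ such that, for all sufficiently large $q$, every system with at least $r_0q$ vertices and no $\ep$-core is solvable.
\end{theorem}

Fix such a system on $N$ vertices, and let $R=\ceil{N/q}$. Adjacency in this section refers to $J$. It suffices to find an $R$-layout of the system itself: since $N>(R-1)q$, the dummy vertices can then be inserted with at least $R-1$ vertices between any two of them.

We use the constants
\[
\beta=\ep^{35}/2,\quad\theta=\beta^2,\quad\zeta=\beta^3,\quad L=\eta^{-10^6},\quad\ell=L^5,\quad\rho=\ell^2,\quad D=100\ell\rho,\quad P=\rho^3,
\]
and $\omega=2^{-\eta^{-1/3}}$. As $\eta$ is small, $\omega$ is smaller than any fixed power of $\eta$ that occurs below. Put $\beta_v=\eta^7/2$ for $v\in X$, and $\beta_v=\beta$ otherwise. Constants in $O(\cdot)$ may depend on $\eta$, but not on $q$ or $N$. Note that $N$ may be arbitrarily large in terms of $q$.

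\subsection{The Cover}

\subsubsection{Lemmas}

We first replace the weights by bounds on intersections with certain sets.

\begin{lemma}\label{caps}
There is an indexed family $\cA$ of vertex sets, with integers $\eta^{-1/2}/5\leq b(A)\leq\sqrt q$, such that $|A|\leq2\sqrt\xi\,b(A)q$ for all $A\in\cA$ and $\sum_{A\ni v}b(A)^{-2}\leq4$ for all $v$. Each vertex $v$ lies in at most $\sum_iw_i(v)$ of these sets. Moreover, call $W$ \emph{light} if $|W\cap A|\leq b(A)$ for all $A\in\cA$. Then $w_i(W)\leq q/500$ for every light set $W$ and every $i$.
\end{lemma}

\begin{proof}
For each $i$ and each power of two $b$, let $A_{i,b}=\{v:q/(4b^2)<w_i(v)\leq q/b^2\}$. By (S3) this set is empty unless $b$ is in the stated range. Split it evenly into $\ceil{|A_{i,b}|/(\sqrt\xi\, bq)}$ sets $A$, and put $b(A)=b$. The bound on $\sum_{A\ni v}b(A)^{-2}$ follows from (S1). If $W$ is light, then, summing over $b$ in the stated range,
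\[
w_i(W)\leq\sum_b\Big(\frac{|A_{i,b}|}{\sqrt\xi\,bq}+1\Big)\frac qb\leq\frac{4w_i(V(J))}{\sqrt\xi\,q}+10\sqrt\eta\,q\leq\frac q{500}.\qedhere
\]
\end{proof}

We also need a higher-moment form of the Efron-Stein inequality.

\begin{lemma}[{\cite[Theorem 2]{BBLM}}]\label{moments}
Let $Z$ be a bounded function of finitely many independent variables. Let $Z^{(u)}$ be its value after resampling variable $u$, and let $\Sigma$ be the expectation of $\sum_u(Z-Z^{(u)})^2$ given the original variables. Then $\|Z-\EE Z\|_p\leq4\sqrt{p\,\|\Sigma\|_{p/2}}$ for all $p\geq2$.
\end{lemma}

\subsubsection{Building the cover}

Let $g=\ceil{(1-\theta)q/(PL)}$ and $T=gPL$. We distribute the vertices among $g$ \emph{groups}, each made up of $P$ \emph{blocks}. The \emph{data} of a vertex $v$ are a uniformly random block, a \emph{priority} $\tau_v$ and a \emph{label} $\lambda_v$ that are uniform in $[0,1]$, and the randomness for the choices that $v$ makes below. All of these are independent. Call $v$ \emph{late} if $\tau_v>1-2\theta$.

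\medskip
\noindent\textbf{Step 1.} Color each block separately with colors $0,\dots,L-1$. First discard every non-late vertex that ends a path with $\rho$ edges inside its block along which the priorities increase. Treat the other non-late vertices in order of increasing priority. If at least $(1-\theta-\tau_v)L/2$ colors are so far unused on the neighbors of $v$ in its block, then $v$ takes one of them uniformly at random. Otherwise $v$ is discarded. Finally, each late vertex takes a uniformly random color, regardless of its neighbors.

\medskip
The remaining steps are applied to a linear or cyclic \emph{list} of distinct groups. Each group contributes $PL$ consecutive \emph{times}. Its time number $aP+b$, where $1\leq b\leq P$, corresponds to color $a$ in block $b$, and we say that this block \emph{serves} the time. Any $P$ consecutive times are served by distinct blocks. The \emph{home} of a colored vertex is the time corresponding to its block and color. Let $V_t^0$ and $U_t$ be the sets of non-late and late vertices with home $t$, respectively.

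We maintain \emph{layers} $V_t$, starting with $V_t=V_t^0$. Time $t$ is \emph{free} for $v$ if $v$ currently has no neighbor in $V_{t-3}\cup\dots\cup V_{t+3}$. Times beyond the ends of a list are ignored.

\medskip
\noindent\textbf{Step 2.} Move from $V_t$ to $U_t$ every vertex of $X$ that has an $F$-neighbor in $V^0_{t-3}\cup\dots\cup V^0_{t+3}$.

\smallskip
\noindent\textbf{Step 3.} Call adjacent vertices $u\in U_s$ and $v\in U_t$ \emph{rivals} if $|s-t|\leq2\ell+3$. Discard every vertex that ends a path of rivals with $\rho$ edges along which the priorities decrease. Treat the other vertices of $\bigcup_tU_t$ in order of decreasing priority. If $v\in U_t$ and at least $\beta_v\ell$ times in $[t-\ell,t+\ell]$ are free for $v$, then $v$ picks one of these times uniformly at random and joins its layer. Otherwise $v$ is discarded.

\smallskip
\noindent\textbf{Step 4.} A path $v_0\dots v_j$ is \emph{ascending} if for some $s$ we have $v_i\in V_{s+i}$ for all $i$. Discard every vertex that ends an ascending path with $\ell$ edges. After this, define the \emph{offset} $o(v)$ to be the largest label on any ascending path ending at $v$, including the trivial path.

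\smallskip
\noindent\textbf{Step 5.} Simultaneously for all $t$ and $A\in\cA$ with $|A\cap V_t|>b(A)$, discard the vertices of $A\cap V_t$.

\medskip
In every outcome, the layers are independent and light, and edges of $F$ join layers at least four apart. Furthermore,
\begin{equation}\label{offset}
o(u)\leq o(v)\quad\text{whenever $u\in V_t$ and $v\in V_{t+1}$ are adjacent.}
\end{equation}

Discarding the ends of long monotone paths makes the greedy steps local, as in \cite{NO}. Precisely, at any stage up to the end of Step 4, consider whether $v\in V_t$, its offset if so, and whether $t$ is free for $v$. These are determined by the data of $v$ and of the vertices reachable from $v$ in at most $D$ steps within the blocks serving $[t-D,t+D]$.

Call a time \emph{central} if it is more than $D$ steps from the ends of the list. The blocks are symmetric, the colors within a block are symmetric, and $P>2D$. So the distribution of the process around a central time does not depend on the time or on the list. We refer to this as \emph{stationarity}.

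\begin{lemma}\label{estimates}
Let $t$ be a central time and let $v$ be a vertex.
\begin{enumerate}
\item For distinct $v_1,\dots,v_j$ and any $t_1,\dots,t_j$, the probability that $v_i\in V_{t_i}$ for all $i$ is at most $(\eta^{-1}/q)^j$ after Step 1 and at most $(\eta^{-9}/q)^j$ after Step 3.
\item $\PP(N(v)\cap V_t^0=\emptyset)\geq(2\beta_v)^{1/7}$.
\item After Step 4, $\PP(v\in V_t)\geq(1-\zeta)/T$ and $\PP(t\text{ is free for }v)\geq\beta/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Condition on all blocks and priorities. Given the past, any specified outcome of a choice by $u$ has probability at most $2/((1-\theta-\tau_u)L)$ for a non-late color, $1/L$ for a late color, and $1/(\beta_u\ell)$ in Step 3. Multiply these bounds, sum over the possible homes, and average over the blocks and priorities, which are independent. After Step 1, each vertex with a specified home contributes a factor of at most
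\[
\frac{2\ln(1/\theta)+2\theta}{T}\leq\frac1{\eta q}.
\]
A vertex outside $X$ makes a choice in Step 3 only if it is late. So after Step 3 its factor is at most $1/(\eta q)+6\theta/(\beta T)$. The factor of a vertex in $X$ is at most $(1+6\eta^{-7})/(\eta q)$. Both are at most $\eta^{-9}/q$.

(ii) Let $Y=|N(v)\cap V_t^0|$. By symmetry $\EE Y\leq\deg(v)(1-2\theta)/T\leq\deg(v)/q$. This suffices if $v\in X$ or $\deg(v)\leq(1-\ep^2/16)q$. Otherwise $N(v)$ contains at least $\ep^2q^2/20$ non-edges, by Fact \ref{sparse}.

Let $xy$ be one of them. With probability $(L/(10T))^2$, both $x$ and $y$ lie in the block serving $t$ and have priority at most $1/10$. Given this, with probability at least $1/2$ each has at most $L/5$ neighbors of priority at most $1/10$ in the block, and neither ends an increasing path with $\rho$ edges. Here we use Chebyshev's inequality and the bound $(2L)^\rho/\rho!$ on the expected number of such paths ending at a vertex.

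Fix such blocks and priorities, with $\tau_x<\tau_y$ say. Then $x$ and $y$ are both colored. A vertex of priority at most $1/10$ that takes a color has at least $2L/5$ options. So each earlier neighbor of $y$ in the block gets the same color as $x$ with probability at most $5/(2L)$. Hence the color of $x$ is available to $y$ with probability at least $1/2$, and $y$ takes it with probability at least $1/(2L)$ overall. By the symmetry of colors, $\PP(x,y\in V_t^0)\geq1/(400q^2)$.

It follows that $\EE\binom Y2\geq\ep^2/8000$, while (i) gives $\EE\binom Y2^2\leq\eta^{-5}$. By the Cauchy-Schwarz inequality, $\PP(Y\geq2)\geq\ep^5$. Thus $\PP(Y=0)\geq1-\EE Y+\PP(Y\geq2)\geq\ep^5$.

(iii) Let $\mathcal E$ be the event that all of the following hold:
\begin{itemize}[itemsep=0pt]
\item after Step 1, at least $3\beta_v\ell$ times in $[t-\ell,t+\ell]$ are free for $v$;
\item at most $15\theta\ell$ late neighbors of $v$ have their home within $2\ell+3$ of $t$;
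\item at most $50\xi\ell$ neighbors of $v$ with their home in this range are moved in Step 2.
\end{itemize}
We estimate its probability in a modified model, in which each vertex joins each of the relevant blocks independently with probability $L/T$, using independent data in each. The two models can be coupled independently at each vertex so that they differ there with probability $O(q^{-2})$. A difference matters only if it is at $v$ or is joined to $v$ by a path of length at most $D$ through these blocks. The expected number of such paths is $O(1/q)$, so the change of model costs $O(1/q)$.

In the modified model the sets $V_s^0$ are independent, so by (ii) each time is free for $v$ after Step 1 with probability at least $2\beta_v$. The three counts have means at least $4\beta_v\ell$, at most $9\theta\ell$, and at most $25\xi\ell$, respectively. Each is a sum of at most $5\ell$ terms indexed by times. Each term has second moment at most $2L^2$, and terms more than six apart are independent. Chebyshev's inequality gives $\PP(\mathcal E)\geq1-L^{-2}$ in the original model. The same holds given that $v$ lies in the block serving $t$, since this affects only seven terms of each sum.

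With probability at least $\beta$, the event $\mathcal E$ holds and $t$ is free for $v$ after Step 2. Given any such outcome, a neighbor of $v$ joins one of $V_{t-3},\dots,V_{t+3}$ in Step 3 with probability at most $7(15\theta/\beta+100\xi/\eta^7)\leq1/2$. This proves the second assertion.

For the first assertion, we bound the losses step by step. If $v$ is not late, then its number of earlier neighbors in its block is binomial with mean at most $(\tau_v+\theta)L$. It runs out of colors only if this number exceeds its mean by at least $\theta L/2$. So $v$ is discarded in Step 1 with probability at most $4/(\theta^2L)+(2L)^\rho/\rho!\leq\zeta/3$.

If $v\in U_t$ and $\mathcal E$ holds, then $v$ has enough free times in Step 3. Indeed, each earlier rival destroys at most seven of them, and if $v\notin X$ then all its earlier rivals are late. So the probability that $v\in U_t$ and $v$ is discarded in Step 3 is at most
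\[
\frac LT\Big(L^{-2}+\frac{(10\ell L)^\rho}{\rho!}\Big)\leq\frac{\zeta}{3T}.
\]
By stationarity, the probability that $v\in V_t$ after Step 3 equals the probability that $v$ has home $t$ and survives Step 3. This is at least $(1-2\zeta/3)/T$.

Finally, a vertex placed in Step 3 lies on no non-trivial ascending path. At most $q^\ell$ paths with $\ell$ edges end at $v$. By the symmetry of colors, each of them runs through $V^0_{t-\ell},\dots,V^0_t$ with probability at most $((1-2\theta)/T)^{\ell+1}$. Since $(1-2\theta)q/T\leq1-\theta$, Step 4 costs at most $(1-\theta)^\ell/T\leq\zeta/(3T)$.
\end{proof}

If $v$ is discarded from $V_t$ in Step 5, then $V_t$ contained a \emph{witness}: a subset of some $A\in\cA$ that contains $v$ and has size $b(A)+1$. Summing the bound of Lemma \ref{estimates}(i) over all possible witnesses gives at most
\begin{equation}\label{witness}
\frac{\eta^{-9}}q\sum_{A\ni v}\big(2e\sqrt\xi\,\eta^{-9}\big)^{b(A)}\leq\frac{\eta^{-9}}q\sum_{A\ni v}2^{-b(A)}\leq\frac\omega q .
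\end{equation}

Call a time \emph{inner} if it is more than $D$ steps from both ends of its own group. The outcome at an inner time is the same for every list containing that group. Split each $A\in\cA$ into at most $b(A)$ non-empty sets of size at most $q$. These sets and the neighborhoods $N(v)$ are the \emph{test sets}. Each vertex lies in at most $q$ test sets. Let $j_0=\ceil{\zeta g}$. For each test set $B$ we consider the following bad events.
\begin{enumerate}[label=(B\arabic*)]
\item After Step 4, more than $3\zeta q$ vertices of $B$ lie in no inner layer.
\item $B=N(v)$, and after Step 4 fewer than $\beta q/3$ inner times are free for $v$.
\item Some $2j_0$ groups together contain more than $20\zeta q$ vertices of $B$.
\item In at least $j_0$ groups, Step 5 discards a vertex of $B$ from an inner layer.
\end{enumerate}

\begin{lemma}[Cover Lemma]\label{bad}
For every fixed $c$ and sufficiently large $q$, each bad event has probability at most $q^{-c}$.
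\end{lemma}

\begin{proof}
By Lemma \ref{estimates}(iii), the counts in (B1) and (B2) have means at most $2\zeta q$ and at least $2\beta q/5$, respectively. Write either count as a sum $Z=\sum_aZ_a$ over the groups. Let $B_a$ be the set of vertices reachable in at most $D$ steps, inside group $a$, from the vertices of $B$ in that group. Then $Z_a$ is determined by $B_a$ and its data, and $0\leq Z_a\leq PL+|B_a|$.

Resampling a vertex $u$ changes at most two terms. It changes $Z_a$ only if $u\in B_a$, or if $u$ lies in $B$ or has a neighbor in $B_a$ and moves into group $a$. Such a move has probability $1/g=O(1/q)$. So in Lemma \ref{moments} we have $\Sigma=O\big(\sum_a(1+|B_a|)^3\big)$. Each $|B_a|$ is dominated by the total size of $D+1$ generations of a branching process with offspring distribution $\mathrm{Bin}(q,1/g)$, so each of its moments is $O(1)$. By Minkowski's inequality $\|\Sigma\|_{p/2}=O(q)$ for fixed $p$. Hence $\PP(|Z-\EE Z|>\zeta q)=O(q^{-p/2})$, which deals with (B1) and (B2).

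By Chernoff's inequality, (B3) has probability at most $2^g2^{-20\zeta q}\leq2^{-\zeta q}$. Witnesses in different groups are disjoint. So by Lemma \ref{estimates}(i) and \eqref{witness}, (B4) has probability at most $\binom g{j_0}(PL\omega)^{j_0}\leq2^{-j_0}$.
\end{proof}

\subsection{Connecting}

We order each layer by offset. By stationarity, consecutive layers have nearly the same distribution of offsets. Then \eqref{offset} places about a whole layer's worth of vertices between the ends of each edge.

\begin{lemma}[Connected cover lemma]\label{connected}
There are an outcome of the data and a cyclic list of groups with the following properties. Let $W$ be the set of vertices in no layer, and order $V(J)\setminus W$ cyclically by time, and within each layer by increasing offset, breaking ties arbitrarily.
\begin{enumerate}
\item Every layer has at least $R$ vertices, and every edge of $J-W$ has length at least $R$.
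\item Every vertex has at least $\beta q/4$ free times, and $|W\cap B|\leq23\zeta q$ for every test set $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a central time $t$, let $\Phi(x)$ be the expected number of $v\in V_t$ with $o(v)\leq x$ after Step 4. This function is continuous and does not depend on $t$ or on the list. By Lemma \ref{estimates}(iii), and since $r_0$ is large, $\Phi(1)\geq(1-\zeta)N/T\geq(1+\theta/2)R$. Also $\Phi(1)=O(R)$. The \emph{error} of $t$ is
\[
\sup_x\big|\,|\{v\in V_t:o(v)\leq x\}|-\Phi(x)\big|,
\]
where $V_t$ is now the layer after Step 5.

Consider a list of two groups, a central time $t$, and a fixed $x$. Let $Z$ be the count whose mean is $\Phi(x)$. Resampling $u$ can change $Z$ only if $u$ lies in one of the two groups before or afterwards, which has probability at most $4/g$. The change is then at most the number of vertices reachable from $u$ in at most $D$ steps through the two groups. This number is independent of the data of $u$ and has second moment $O(1)$. So Lemma \ref{moments} gives $\mathrm{Var}(Z)=O(N/g)=O(R)$.

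Apply Chebyshev's inequality, with deviation $\zeta R$, at $O(1)$ values of $x$ between which $\Phi$ increases by at most $\zeta R$. By \eqref{witness}, Step 5 removes more than $\zeta R$ vertices from $V_t$ with probability at most $\omega/\zeta$. So the error of $t$ exceeds $3\zeta R$ with probability at most $O(1/R)+\omega/\zeta$.

Call an unordered pair of groups \emph{good} if, in both of its orders, every central time has error at most $3\zeta R$. A pair fails to be good with probability at most $4PL(O(1/R)+\omega/\zeta)\leq\zeta^2$, by the choice of $r_0$. So with probability at least $0.9$, all but $\zeta g^2/10$ pairs are good.

Starting from this sample, resample bad events until none occurs. There are at most $8qN$ bad events. Each depends on the data of at most $q^{D+5}$ vertices. The data of one vertex affect at most $q^{D+5}$ bad events, and affect the outcome for at most $q^{D+5}$ vertices, over all lists. By Lemma \ref{bad} we may apply Lemma \ref{LLL}(a) with $x_E=q^{-2D-14}$. The expected number of vertices whose outcome is affected by the resampling is then at most $16N/q^3\leq16R/q^2$. So this number is at most $\zeta R$ with probability at least $0.9$. We obtain data for which no bad event occurs and for which, in all but $\zeta g^2/10$ pairs of groups, every central time in both orders has error at most $4\zeta R$.

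Delete the groups lying in at least $g/5$ of the exceptional pairs; there are at most $\zeta g$ of them. As in \cite[Lemma 2.2]{DFK}, Dirac's theorem arranges the other groups in a cyclic list in which no consecutive pair is exceptional. Every time of this list is central in some consecutive pair and has the same outcome there. So every time has error at most $4\zeta R$, and in particular $|V_t|\geq R$.

Let $u\in V_t$ and $v\in V_{t+1}$ be adjacent, and let $x=o(u)$. By \eqref{offset}, the vertices of $V_t$ with offset above $x$ and the vertices of $V_{t+1}$ with offset below $x$ all lie between $u$ and $v$. Their number is at least
\[
(\Phi(1)-\Phi(x)-8\zeta R)+(\Phi(x)-4\zeta R)\geq R .
\]
Every other arc joining the ends of an edge contains a whole layer. This proves (i).

Since (B2) does not occur, each vertex has at least $\beta q/3-\zeta T\geq\beta q/4$ free times. A vertex of $W\cap B$ is either counted in (B1), or lies in a deleted group, or lies in a group counted in (B4). There are at most $2j_0$ groups of the last two kinds, so (B3) completes the proof of (ii).
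\end{proof}

\subsection{Inserting the remaining vertices}

\begin{proof}[Proof of Theorem \ref{large}]
Take the ordering from Lemma \ref{connected}. Let each $v\in W$ choose one of its free times, uniformly and independently. Each time is chosen with probability at most $p=4/(\beta q)$. We wish to avoid two kinds of events: that two given adjacent vertices choose times at most three apart, and that $b(A)+1$ given vertices of some $A\in\cA$ choose the same time. For an event $E$ involving $j$ vertices, let $x_E=2^j\PP(E)$. The sum of $x_E$ over the events involving $v$ is at most
\[
23\zeta q\cdot4\cdot7p+\sum_{A\ni v}2\,(46e\zeta qp)^{b(A)}\leq\frac12 ,
\]
because $|W\cap A|\leq23\zeta b(A)q$ and $\zeta qp=4\beta^2$. So $\prod_{E'\sim E}(1-x_{E'})\geq2^{-j}$, and Lemma \ref{LLL}(a) applies.

Insert each $v\in W$ anywhere in its chosen layer. No edge gets shorter. Edges that meet $W$ and edges of $F$ join layers at least four apart, so they have length at least $3R$. Any $4R$ consecutive vertices meet at most five layers, and each layer is now a union of two light sets. So by Lemma \ref{caps} each $w_i$ sums to at most $q/50$ on them, and we have an $R$-layout.
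\end{proof}

\section{Non-extremal case: bounded powers}\label{sec:bounded}

The systems in this section have no weights. Call such a system \emph{$\nu$-suitable} if $|X|\geq1/\nu$ and there is a set $X'\subseteq X$ with $|X'|\leq\xi q$ such that $F-X'$ has at most $\nu q^2$ edges.

\begin{theorem}\label{bounded}
For all $R_0$ and $0<\alpha\leq\ep$ there exists $\nu>0$ such that, for $q\geq1/\nu$, every $\nu$-suitable system with at most $R_0q$ vertices and no $\alpha$-core is solvable.
\end{theorem}

The dummy clique may itself be a core, so we prove a slightly different statement. Given $R$, a \emph{slack interval} in an ordering consists of $2R$ consecutive vertices, among which any $R+1$ consecutive ones are independent in $J$.

\begin{lemma}\label{slack}
For all integers $R\geq1$ and all $0<\alpha\leq\ep$ there exists $\nu=\nu(R,\alpha)>0$ such that the following holds for $q\geq1/\nu$. Suppose a $\nu$-suitable system has $N$ vertices, where $|N-Rq|\leq\nu q$, and has no $\alpha$-core. Then it has a cyclic ordering in which edges of $J$ have length at least $R$, edges of $F$ have length at least $6R$, and there are at least $\nu q$ disjoint slack intervals.
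\end{lemma}

\begin{proof}[Proof of Theorem \ref{bounded} from Lemma \ref{slack}]
Write $|V(J)|=Rq+b$ with $0\leq b<q$. If $R=0$, then the completion has $q$ vertices and we only need the edges of $F$ to have length at least $3$. Theorem \ref{KSS} provides this. So let $R\geq1$ and $\nu_1=\nu(R,\alpha)/(R+1)$. If $b=0$, apply Lemma \ref{slack} directly. If $b>\nu_1q$, then the completion has no $\min\{\alpha,\nu_1\}$-core, and we apply Lemma \ref{slack} to it with $R+1$ in place of $R$.

If $0<b\leq\nu_1q$, apply Lemma \ref{slack} to the system itself and select $(R+1)b$ disjoint slack intervals. Starting at the beginning of one of them, cut the cycle into consecutive pieces. A piece has size $R+1$ if it starts in the first half of a selected interval, and size $R$ otherwise. Each selected interval contains exactly one piece of size $R+1$. Since $Rq+b=R(q-b)+(R+1)b$, the cutting closes up after exactly $q-b$ pieces. Put a dummy vertex after each piece. The pieces are independent, so every edge of the completion has length at least $R+1$. Edges of $F$ have length at least $6R\geq3(R+1)$.

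Only finitely many values $\nu(\cdot,\cdot)$ were used, and we take $\nu$ sufficiently small and below all of them.
\end{proof}

We now prove Lemma \ref{slack}. Suppose first that $R=1$. Then $J$ has $\ceil{\nu q}$ disjoint non-edges, since otherwise it has a clique on at least $(1-3\nu)q$ vertices, and this is an $\alpha$-core. Identify the two ends of each of these non-edges in $F$. Apply Theorem \ref{KSS} with $k=5$ to the complement of the resulting graph, and expand each identified pair into two consecutive vertices. This gives the required ordering.

From now on let $R\geq2$, and choose
\[
\nu\ll1/M\ll\ep'\ll\sigma\ll\pi\ll d\ll\delta\ll\delta_1\ll\alpha,1/R .
\]

\subsection{The Cover}

Let $G$ be the complement of $J$. Apply the degree form of the regularity lemma \cite{KS} to $G$, starting from the partition $\{X',V(J)\setminus X'\}$. We obtain at most $\ep'N$ exceptional vertices and at most $M$ \emph{clusters} of a common size $m$. Call two distinct clusters \emph{compatible} if they form an $\ep'$-regular pair of density at least $d$ in $G$. Each vertex in a cluster has at most $2dN$ neighbors in $G$ outside the clusters compatible with its own. Each cluster is either \emph{restricted}, meaning contained in $X'$, or \emph{ordinary}, meaning disjoint from $X'$. A vertex is \emph{compatible} with a cluster if it has at least $dm$ neighbors there in $G$.

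The \emph{mass} of a family of clusters is its number of vertices divided by $(1+\sqrt d)q$. The following properties hold.
\begin{enumerate}[label=(M\arabic*)]
\item The clusters not compatible with a given cluster or vertex have mass at most $1$. For a restricted cluster or a vertex of $X$, they have mass at most $1-\eta$.
\item The total mass $\Lambda$ lies in $[R-\delta,R]$, and the restricted clusters have mass at most $\xi$.
\item For $1\leq j<R$, every family of mass at least $j-\delta_1$ contains $j+1$ pairwise compatible clusters. Such tuples make up at least a $\delta$ fraction of all $(j+1)$-tuples of clusters.
\end{enumerate}
The first two follow from (S1) and the definitions. For (M3), take $\ceil{(j-\delta_1)q}$ vertices from the family. They induce a subgraph of $G$ whose minimum degree is at least a $1-1/j-2\delta_1$ fraction of its order. Suppose this subgraph has fewer than $\delta_1q^{j+1}$ copies of $K_{j+1}$. By the removal lemma and the Erd\H{o}s-Simonovits stability theorem (see \cite{KS,Si}), it differs from a balanced complete $j$-partite graph in at most $\alpha^3q^2$ edges. Any one of the parts then contradicts Fact \ref{sparse}. So there are at least $\delta_1q^{j+1}$ copies. At most $2dN^{j+1}$ of them contain an edge that does not join compatible clusters, and (M3) follows.

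A \emph{frame} is a sequence $(U_1,\dots,U_R)$ of pairwise compatible ordinary clusters, and a \emph{round} of the frame is the word $U_1\dots U_R$. A \emph{pattern} consists of seven rounds of a frame, where the last letter may be replaced by a restricted cluster $W$ that is compatible with all of $U_1,\dots,U_R$. We identify a pattern with the vector $p$ in which $p(U)$ is one seventh of the number of occurrences of $U$. Its entries sum to $R$.

The next lemma is a linear programming argument of the kind used by Keevash and Mycroft \cite{KM}.

\begin{lemma}[Cover Lemma]\label{LP}
Suppose $(1-\sqrt\sigma)m\leq m_U\leq m$ for every cluster $U$. Then the vector $(m_U)$ is a non-negative combination of at most $M$ patterns.
\end{lemma}

\begin{proof}
In this proof, compute masses as though $U$ had $m_U$ vertices. Properties (M1)--(M3) remain true. By Carath\'eodory's theorem, we need only show that $(m_U)$ lies in the cone generated by the patterns. If it does not, then Farkas' lemma gives $y$ with $\sum_Uy_Um_U>0$ and $y\cdot p\leq0$ for every pattern $p$. Order the clusters by decreasing $y_U$. We will find a convex combination $p$ of patterns such that every non-empty initial segment $S$ satisfies
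\begin{equation}\label{dominate}
p(S)\geq\min\{R,\ \mathrm{mass}(S)+\delta\}\geq(R/\Lambda)\,\mathrm{mass}(S).
\end{equation}
The two outer expressions are equal when $S$ contains all clusters. So summation by parts gives $y\cdot p\geq(R/\Lambda)\sum_Uy_U\,\mathrm{mass}(U)>0$, a contradiction.

Let $s$ be the mass of the ordinary clusters in $S$, and let $j=\ceil s$. To build a frame \emph{greedily} is to keep adding the first ordinary cluster compatible with all those chosen so far. The bounds in the following list come from (M1).
\begin{itemize}[itemsep=1pt]
\item Let $p_0$ be the pattern of the greedy frame, with no letter replaced. Then $p_0(S)\geq j$.
\item For $1\leq i<R$, take the shortest initial segment with ordinary mass at least $i-\delta_1$. Use (M3) to choose $i+1$ pairwise compatible ordinary clusters in it, and extend them greedily to obtain $p_i$. If $s\geq i-\delta_1$, then $p_i(S)\geq\max\{i+1,j\}$.
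\item Let $W$ be the first restricted cluster. If there is none, or if $W$ is preceded by ordinary mass greater than $R-1$, let $p_*=p_0$. Otherwise build a frame greedily among the clusters compatible with $W$, and let $p_*$ be its pattern with last letter $W$. The $i$th cluster of this frame lies in $S$ whenever $s>i-\eta$.
\end{itemize}
Give $p_*$ the coefficient $\eta/4$, give $p_i$ the coefficient $c_i=(\delta_1/(4R))^i$ for $i\geq1$, and give the rest to $p_0$. Note that $R\sum_{i\geq1}c_i\leq\delta_1/2$, and that $R\sum_{i>j}c_i\leq c_j/2$ for $j\ge1$.

If $s\leq j-\eta$, then $p_*(S)\geq j-1$, so $p(S)\geq j-\eta/4-\delta_1/2\geq s+\xi+\delta$. Now assume $s>j-\eta$. If $j=R$, then all our patterns are supported in $S$, so $p(S)=R$. If $j<R$, then $p_*(S)\geq j$, and there are three cases.
\begin{itemize}[itemsep=1pt]
\item If $S$ contains a restricted cluster, then $p_*(S)\geq j+1/7$, so $p(S)\geq j+\eta/28-\delta_1/2\geq s+\xi+\delta$.
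\item If it contains none and $s<j-\delta_1$, then $p(S)\geq j-\delta_1/2\geq s+\delta$.
\item If it contains none and $s\geq j-\delta_1$, then $j\geq1$ and $p(S)\geq j+c_j-R\sum_{i>j}c_i\geq s+\delta$.
\end{itemize}
This proves \eqref{dominate}.
\end{proof}

\subsection{Connecting}

Since $|X|\geq1/\nu$, there are $\ceil{\nu^{-1/2}}$ vertices of $X$ that are all compatible with exactly the same clusters. Call them \emph{links}, and let $\cO$ be the family of ordinary clusters compatible with them. By (M1) and (M2),
\begin{equation}\label{extend}
\text{for any $R-1$ or fewer clusters, some member of $\cO$ is compatible with all of them.}
\end{equation}
Consider words whose letters are clusters or links. Two positions are \emph{tied} if their distance is less than $R$, or if their distance is less than $6R$ and one of them carries a restricted cluster or a link. A word is \emph{sound} if tied positions always carry compatible letters; in particular, no two links are tied. Repeating a pattern gives a sound word.

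\begin{lemma}[Connecting Lemma]\label{frames}
For any two frames there is a sound word, of length bounded in terms of $M$ and $R$, that begins with seven rounds of the first frame, ends with seven rounds of the second, and contains no restricted cluster.
\end{lemma}

\begin{proof}
We pass through a sequence of frames, writing seven rounds of each. If two frames differ in one entry, then rounds of one can directly follow rounds of the other. So by \eqref{extend} we may change entries one at a time and assume that both frames lie in $\cO$.

Suppose that frames $(U_1,\dots,U_R)$ and $(U_1',\dots,U_R')$ in $\cO$ differ only in entries $i<j$. Between their rounds, write one round of the second frame with entry $i$ replaced by a link. Any $R$ consecutive letters are then the entries of one of the two frames, possibly with entry $i$ replaced by the link. So the word is sound. Thus we may change two entries at once, and in particular we may reorder a frame.

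The rest is a standard induction; compare \cite{WW}. Suppose two frames in $\cO$ share a set $\mathcal C$ of clusters, and induct downwards on $|\mathcal C|$. The case $|\mathcal C|\geq R-2$ has just been done. Otherwise take clusters $U$ and $U'$ outside $\mathcal C$ from the two frames. By \eqref{extend}, some $U''\in\cO$ is compatible with all of $\mathcal C\cup\{U,U'\}$, and both $\mathcal C\cup\{U,U''\}$ and $\mathcal C\cup\{U',U''\}$ extend to frames in $\cO$. This gives a chain of four frames in which consecutive frames share more than $|\mathcal C|$ clusters.
\end{proof}

We turn words into sequences of vertices by the usual greedy embedding \cite{KS}, modified to avoid $F$. Call a vertex outside $X'$ \emph{calm} if it has at most $\sqrt\nu q$ neighbors in $F-X'$. All but $2\sqrt\nu q$ vertices outside $X'$ are calm. Each unfilled position has a \emph{candidate set} inside its cluster. To fill a position, choose an unused vertex of its candidate set such that:
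\begin{itemize}[itemsep=0pt]
\item it is adjacent in $G$ to at least a $d/2$ fraction of the candidate set of each unfilled position tied to this one;
\item if the cluster is ordinary, then it is calm and has no $F$-neighbor among the calm vertices already placed within distance $6R$.
\end{itemize}
Then intersect the candidate sets of the tied positions with its neighborhood in $G$. A candidate set always keeps at least a $(d/2)^{12R}$ fraction of its original size. As long as the candidate sets have size at least $\ep'm$, regularity shows that the two conditions exclude at most $13R\ep'm$ vertices.

\subsection{Inserting the remaining vertices}

We use the absorbing method of R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS}. An \emph{absorber} is a sequence of $14R$ distinct vertices together with a frame, subject to three conditions.
\begin{enumerate}[label=(A\arabic*)]
\item Apart from the one in position $7R$, the vertices are calm and follow fourteen rounds of the frame.
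\item Within the sequence, the ends of an edge of $J$ are at least $R$ apart, and the ends of an edge of $F$ are at least $6R$ apart.
\item Write one more round of the frame at each end. For each added position, at least $(d/2)^Rm$ vertices of its cluster are adjacent in $G$ to all vertices of the sequence at distance less than $R$.
\end{enumerate}
The absorber \emph{accepts} a vertex $v$ outside it if $v$ has no $F$-neighbor in the absorber and no $J$-neighbor in positions $6R+1,\dots,8R-1$. Inserting $v$ after position $7R$ then creates no short edge. It also creates a slack interval, formed by $v$ and these $2R-1$ vertices.

\begin{lemma}\label{absorbers}
There is a family of disjoint absorbers, containing no link and at most $20R\sigma m$ vertices of each cluster, such that every vertex is accepted by at least $\pi\sigma N/4$ of them.
\end{lemma}

\begin{proof}
Choose clusters $U_1,\dots,U_R,W$ uniformly and independently, and with probability $1/2$ reset $W=U_R$. Write fourteen copies of $U_1\dots U_R$ and put $W$ in position $7R$. Choose a uniformly random vertex from the cluster in each position. We claim that, for each $v$, the result is an absorber accepting $v$ with probability at least $\pi$.

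Suppose first that the restricted clusters compatible with $v$ have mass less than $\delta_1/2$. Then the ordinary clusters compatible with $v$ have mass at least $R-1-\delta_1$. By (M3), with probability at least $\delta/2$ we have $W=U_R$ and $(U_1,\dots,U_R)$ is a frame of clusters compatible with $v$.

Otherwise, require $W$ to be restricted and compatible with $v$. Require each of $U_1,\dots,U_{R-1}$ to be ordinary and compatible with $v$, with $W$ and with its predecessors. Require $U_R$ to be ordinary, to be compatible with $W,U_1,\dots,U_{R-1}$, and to contain at most $m/2$ of the $F$-neighbors of $v$. By (M1) and (M2), the choices for each $U_i$ have mass at least $\eta-\delta-3\xi\geq\eta/2$. So all requirements are met with probability at least $\delta/2$.

In either case, run the greedy embedding on the fourteen rounds, keeping one unfilled round at each end with whole clusters as its initial candidate sets. In the fourteen rounds, start from the neighbors of $v$ in $G$ if the cluster is compatible with $v$. For $U_R$ in the second case, start instead from the vertices other than $v$ and its $F$-neighbors. Each position offers at least $(d/2)^{13R}m$ choices, and each outcome is an absorber accepting $v$. This proves the claim.

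Take $\floor{\sigma N}$ independent random sequences of this kind. By Chernoff's inequality, with probability at least $0.9$ every vertex is accepted by at least $\pi\sigma N/2$ of them and every cluster is used at most $20R\sigma m$ times. The expected number of sequences that meet another sequence or a link is at most $500R^2\sigma^2N$. Since $\sigma\ll\pi$, with probability at least $0.9$ there are at most $\pi\sigma N/4$ such sequences. Delete these, and delete the sequences that are not absorbers.
\end{proof}

\begin{proof}[Proof of Lemma \ref{slack} for $R\geq2$]
Surround each absorber from Lemma \ref{absorbers} by seven rounds of its frame on each side, and concatenate those that have the same frame. This gives at most $M^R$ words, in which the positions of the absorbers are already filled. Let $m_U$ be $m$ minus the number of positions of these words that use the cluster $U$. Then $m_U\geq(1-\sqrt\sigma)m$.

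By Lemma \ref{LP}, $(m_U)=\sum_az_ap_a$ for at most $M$ patterns $p_a$ and some $z_a\geq0$. For each $a$, form a \emph{run} by repeating $p_a$ exactly $\floor{(1-2\sqrt{\ep'})z_a/7}$ times. Use Lemma \ref{frames} to join all the words and runs into one cyclic word. The connections have total length bounded in terms of $M$ and $R$, so we can use distinct links in them. Each cluster has between $\sqrt{\ep'}m$ and $3\sqrt{\ep'}m$ more vertices than the cyclic word requires.

First fill all positions outside the runs. By (A3) and soundness, we can start with candidate sets of size at least $(d/2)^Rm$ that respect all ties to absorbers and links. In this phase at most $2\sqrt\sigma m$ vertices of any cluster are in use. Since $\sigma\ll d$, the embedding succeeds. At its end, delete the used vertices from the candidate sets of those unfilled positions that are tied to filled ones. Each of these sets still has size at least $\sqrt\sigma m$.

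Now extend the runs inwards from both ends, taking turns among the at most $2M$ ends and filling one position at a time. When a position is about to be tied to a filled position for the first time, set its candidate set to be the unused part of its cluster. This part has size at least $\sqrt{\ep'}m$. Every position is filled within $20RM$ steps of the moment its candidate set was set, or of the start of this phase. Since $(d/2)^{12R}\sqrt{\ep'}m>13R\ep'm+20RM$, the embedding again succeeds.

In the resulting cyclic ordering, tied vertices are adjacent in $G$, and calm vertices at distance less than $6R$ are not adjacent in $F$. Together with (A2), this shows that edges of $J$ have length at least $R$ and edges of $F$ have length at least $6R$. The number of unused vertices lies between $\sqrt{\ep'}N/2\geq\nu q$ and $4\sqrt{\ep'}N\leq\pi\sigma N/4$. Assign them greedily to distinct absorbers that accept them, and insert them. This gives the required ordering and its slack intervals.
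\end{proof}

\section{Proof of Theorem \ref{comp}}\label{sec:final}

Let $r_0$ be given by Theorem \ref{large}, let $h=\ceil{10r_0/(\eta\xi)}+2$, and choose absolute constants
\[
1/q_0\ll\phi_{2h}\ll\dots\ll\phi_1\ll\phi_0\ll\ep,1/r_0 .
\]
Suppose that $q\geq q_0$ and that $H$ is a counterexample with $r$ minimal. We use the notation of Section \ref{sec:ext}. It suffices to verify one of the conditions of Lemma \ref{extension}.

By Lemma \ref{system}, the system $\cS_{I_0}$ has no $\ep$-core. If it has at least $r_0q$ vertices, then Theorem \ref{large} gives condition (a). So assume it has fewer. In particular, $\sum_it_i\leq|\bigcup_iX_i|<r_0q$. If $\sum_i(q-|K_i^*|)\geq3r_0q$, then pad $\cS_{I_0}$ to $r_0q$ vertices with isolated vertices, and Theorem \ref{large} gives condition (b). So assume this sum is smaller. By the definition of $t_i$ we have $\ep_iq\leq(q-|K_i^*|)+2t_i+1$, and therefore
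\begin{equation}\label{total}
\sum_{i:\,\ep_i\geq2/q}\ep_i\leq10r_0 .
\end{equation}

\emph{Choosing the cores to remove.} Let $f$ be the number of indices $i$ with $X_i\neq\emptyset$. By \eqref{total}, for at least two of the $h$ disjoint intervals $[\phi_{2l+2},\phi_{2l})$, the values $\ep_i$ in the interval sum to at most $\eta\xi$. For one of these we also have $f\notin(1/\phi_{2l},1/\phi_{2l+2}]$. Fix this $l$, and write $\phi^+=\phi_{2l}$, $\phi=\phi_{2l+1}$ and $\phi^-=\phi_{2l+2}$. Let
\[
I=\begin{cases}\{i:\ep_i<\phi\text{ and }X_i=\emptyset\}&\text{if }f\leq1/\phi^+,\\ \{i:\ep_i<\phi\}&\text{if }f>1/\phi^-.\end{cases}
\]
In both cases $|I_0\setminus I|\leq11r_0/\phi^++\eta\xi/\phi$. Let $S$, $J$, $F$, $X$ and $w_i$ refer to $\cS_I$, and let $R=\ceil{|S|/q}$. Then
\[
R\leq r_0+2|I_0\setminus I|\leq\xi/\phi,\qquad\text{and}\qquad w_i(S)\leq2\phi q^2\quad\text{for all }i\in I .
\]
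We show that $\cS_I$ is solvable.

\emph{Replacing the weights by edges.} For each $i\in I$ and each power of two $s$ with $\phi q/\eta<s\leq12\eta q$, at most $4\phi q^2/s$ vertices satisfy $s/2<w_i(v)\leq s$. Split them into at most $16\phi q^2/s^2+1$ sets of size at most $s/4$, and make each set a clique. Let $J'$ be the graph obtained from $J$ in this way.

If $v$ receives $a$ new edges, then $2a\leq\sum_iw_i(v)$, so $\deg_{J'}(v)\leq q-1-a$ by (S1). Likewise $\deg_{J'}(v)\leq(1-2\eta)q$ for $v\in X$. Hence $(J',F,X)$ is a system without weights. A vertex in a $(\phi/8)$-core of $J'$ has received at most $\phi q/8$ new edges, so every $(\phi/8)$-core of $J'$ is a $(\phi/4)$-core of $J$.

In an $R$-layout of the completion of $(J',F,X)$, any $4R$ consecutive vertices include at most four from each new clique. So $w_i$ sums on them to at most
\[
\frac{4R\phi q}\eta+\sum_s4s\Big(\frac{16\phi q^2}{s^2}+1\Big)\leq\Big(\frac{4\xi}\eta+128\eta+96\eta\Big)q\leq\frac q{50}.
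\]
It therefore suffices to show that $(J',F,X)$ is solvable.

\medskip
\noindent\textbf{Case 1:} $f\leq1/\phi^+$.

Here $X$ is empty and $F$ has no edges. The completion has $Rq$ vertices and maximum degree less than $q$. There is nothing to prove if $R\leq1$. Otherwise apply Theorem \ref{KSS} to its complement with $k=R-1$. This is allowed because $R\leq1/\phi_{2h}$ and $q\geq q_0$.

\medskip
\noindent\textbf{Case 2:} $f>1/\phi^-$.

Here every $i\notin I$ has $\ep_i\geq\phi$. By Lemma \ref{system}, $J$ has no $(\phi/4)$-core, so $J'$ has no $(\phi/8)$-core. Let $\nu$ be given by Theorem \ref{bounded} with $R_0=1/\phi$ and $\alpha=\phi/8$. We have $\phi^-\ll\nu$, so \eqref{Xi} gives $|X|\geq\eta(f-|I_0\setminus I|)\geq1/\nu$.

Let $X'$ be the union of the sets $X_i$ with $\phi^-\leq\ep_i<\phi$. By \eqref{Xi} and the choice of $l$, $|X'|\leq\xi q$. In the definition of $F$, every edge that misses $X'$ arises from a pair $(i,x)$ with $x\in X_i$ and $\ep_i<\phi^-$. There are at most $r_0q/\eta$ such pairs. By \eqref{Xi} and Lemma \ref{companions}(ii), each gives at most $(\phi^-/\eta+4(\phi^-)^{1/3})q$ edges. So $F-X'$ has at most $\nu q^2$ edges. Thus $(J',F,X)$ is $\nu$-suitable, and it is solvable by Theorem \ref{bounded}.

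\medskip
In both cases condition (a) of Lemma \ref{extension} holds, so $H$ is not a counterexample. This proves Theorem \ref{comp}, and with it Theorem \ref{main}. \qed

\end{document}
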